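\documentclass{amsart}
\usepackage{amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ll}{\mathcal{L}^1}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Algebraic $K$-theory of $\mathrm{II}_1$ factors with flips}
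\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be the ultrapower of the hyperfinite $\mathrm{II}_1$ factor, or any
$\mathrm{II}_1$ factor in which each separable subalgebra is moved into its
commutant by a self-adjoint unitary. We compute all higher algebraic
$K$-groups of $D$: the even ones vanish, and the Borel regulator identifies
the odd ones with $\R$. We deduce the higher algebraic $K$-groups of the
ultrapower of every unital simple separable nuclear $\JS$-stable $C^*$-algebra
with a unique tracial state.
\end{abstract}
\maketitle

\section*{Introduction}

A basic problem in the $K$-theory of operator algebras is to recover the
algebraic $K$-groups of a $C^*$-algebra, regarded as a discrete ring, from
analytic data. It has been solved for algebras in which an operator can be
repeated infinitely often. Suslin and Wodzicki \cite{sw} proved Karoubi's
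conjecture, that $K_n(A)=\Ktop_n(A)$ for stable $A$, by combining excision with
Higson's homotopy invariance theorem \cite{hig}. With the same two tools
Kandelaki \cite{kan} expressed Kasparov's groups as algebraic $K$-groups of a
$C^*$-category $\mathrm{Rep}(A,B)$. Corti\~nas and Phillips \cite{cp} treated
properly infinite algebras. Corti\~nas and Thom \cite{ct}, following Wodzicki
\cite{wod}, treated algebras stabilized by operator ideals.

A tracial state rules out infinite repetition, and it makes the two theories
differ. For a $\mathrm{II}_1$ factor one has $K_0=\R$ by the trace, and
$K_1=\R$ by the logarithm of the Fuglede--Kadison determinant \cite{fh,lr},
whereas $\Ktop_1=0$. In higher degrees there are regulators, which generalize
the determinant (see \cite{kar} and, recently, \cite{dt}). There are also
comparison theorems with finite coefficients for commutative algebras (see the
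survey \cite{ros}). But, as far as we know, the higher algebraic $K$-groups
have not been determined for any unital $C^*$-algebra with a tracial state.
Even the group $K_3(\C)$ is unknown.

In this paper we determine them for a class of $\mathrm{II}_1$ factors, which
we call factors \emph{with flips}. The class contains the ultrapower $R^\omega$
of the hyperfinite factor $R$, and every $\mathrm{II}_1$ factor embeds in one
of its members. Our main result (Theorem \ref{main}) is that for such a factor
$D$ and all $i\geq 1$,
\begin{equation}\label{intro1}
K_{2i}(D)=0,\qquad b_{2i-1}:K_{2i-1}(D)\xrightarrow{\ \cong\ }\R ,
\end{equation}
where $b_{2i-1}$ is the Borel regulator formed with the trace of $D$. These are
the integral $K$-groups of the discrete ring $D$; nothing is completed or
localized.

There are two consequences. First, for an arbitrary $\mathrm{II}_1$ factor, the
regulator is the only obstruction to killing a class of positive degree in a
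larger $\mathrm{II}_1$ factor (Corollary \ref{kill}). Second, let $B$ be a
unital simple separable nuclear $\JS$-stable $C^*$-algebra with a unique
tracial state, and let $A=B_\omega$ be its norm ultrapower. Then for $i\geq 1$
\begin{equation}\label{intro2}
K_{2i}(A)\cong\ker\bigl(\tau:K_0(A)\to\R\bigr),\qquad
K_{2i-1}(A)\cong\R\oplus\R/\tau(K_0(A))\oplus\Ktop_1(A)
\end{equation}
(Theorem \ref{cstar}). This is a stably finite counterpart of Karoubi's
conjecture. A factor with flips is never separable, and we do not determine
$K_n(R)$ itself for $n\geq 2$; for $R$ we obtain only Corollary \ref{kill}. We
do not consider negative $K$-groups.

The key is to replace direct sums by tensor products. On primitive homology
classes of positive degree both operations induce addition, as in Weibel's work
on Azumaya algebras \cite{wei}. A direct sum doubles the trace of the support
of an operator. A tensor square keeps that trace and roughly doubles the
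distance of the operator from $1$. Thus small norm can be exchanged for small
trace, and infinitely many small classes can be added inside a finite factor.

The paper is arranged as follows.

Section \ref{flips} introduces factors with flips and the operator ideals
attached to them. Section \ref{unit} contains auxiliary facts on the homology
of unitary groups. The use of Gram matrices there is modelled on Dupont--Sah
\cite{ds} and Djament--Vespa \cite{dv}.

In Section \ref{hoch} we show that the purely algebraic Hochschild homology of
$D$ is $\C$ in degree zero and vanishes otherwise. In Section \ref{inf} we
combine this with \cite{ct} to map $K_n(D)$ to a group which is $0$ for even
$n$ and a real line for odd $n$.

The next two sections prove that this map is injective. Section \ref{exc}
contains a quantitative excision statement, and Section \ref{sum} carries out
the infinite summation. The main theorem and its consequences are proved in
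Section \ref{iso}.

\section{$\mathrm{II}_1$ Factors and Flips}\label{flips}

We first fix conventions. Algebras are $\Q$-algebras. Hochschild, cyclic,
negative cyclic and periodic cyclic homology $HH$, $HC$, $HN$, $HP$ are
algebraic and taken over $\Q$. So are tensor products of modules, while for
operators and matrix algebras $\otimes$ has its usual meaning. We put
$A^+=\Q\oplus A$, and extend functors to non-unital algebras by
$F(A)=\ker(F(A^+)\to F(\Q))$. Groups are discrete, $H_*(\Gamma)$ is rational
homology, and ``acyclic'' means rationally acyclic.

The trace of a factor is denoted by $\tau$, and $\omega$ is a free ultrafilter
on $\mathbb N$. A \emph{separable subalgebra} of a $\mathrm{II}_1$ factor is a
unital von Neumann subalgebra with separable predual. It is always contained in
a separable subfactor. If two subalgebras commute and one of them is a factor,
then they generate their tensor product, with the product trace.

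\subsection{Definition and Examples}

\begin{definition}
Let $N$ be a subalgebra of a $\mathrm{II}_1$ factor $D$. A \emph{flip} for $N$
is a self-adjoint unitary $v\in D$ such that $vNv$ commutes with $N$. We say
that $D$ \emph{has flips} if every separable subalgebra has a flip.
\end{definition}

\begin{lemma}\label{examples}
\begin{enumerate}
\item $R^\omega$ has flips.
\item Every $\mathrm{II}_1$ factor $M$ is contained in a factor $D$ with flips.
If $M=R$, one can arrange that every separable subalgebra of $D$ lies in a copy
of $R$.
\item If $D$ has flips, then the commutant in $D$ of every separable subalgebra
contains a unital copy of $R$, and $M_m(D)$ has flips for all $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $R$ as an infinite tensor product of copies of $M_2$. A finite subset
lies, up to a small error in $\|\cdot\|_2$, in the first $k$ factors. These are
exchanged with the next $k$ factors by a self-adjoint unitary. Apply this, with
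errors tending to zero, to representing sequences of countably many generators
of the subalgebra.

(2) Put $M^{(0)}=M$ and
$M^{(\alpha+1)}=(M^{(\alpha)}\vt M^{(\alpha)})\rtimes\Z/2$, where $\Z/2$
exchanges the two tensor factors and $M^{(\alpha)}$ is embedded as the first.
At countable limit ordinals take the tracial completion of the union. All these
algebras are $\mathrm{II}_1$ factors, because the exchange is outer. The union
$D$ over all countable ordinals has a $\|\cdot\|_2$-complete unit ball, so it
is a $\mathrm{II}_1$ factor. A separable subalgebra lies in some
$M^{(\alpha)}$ and has a flip in $M^{(\alpha+1)}$. If $M=R$, then all
$M^{(\alpha)}$ are isomorphic to $R$ by \cite{con}.

(3) Given $N$, choose a copy of $R$ in $D$ and a flip $v$ for the algebra
generated by $N$ and $R$. Then $vRv$ commutes with $N$.

A separable subalgebra of $M_m(D)$ lies in some $M_m\otimes N$. Let $v$ be a
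flip for $N$, and let $C\cong M_m$ be a unital subalgebra of $D$ commuting with
$N$ and $v$. Let $f\in M_m\otimes C$ be the self-adjoint unitary exchanging the
two factors. Then $f(1\otimes v)$ is a flip for $M_m\otimes N$.
\end{proof}

From now on $D$ denotes a $\mathrm{II}_1$ factor with flips.

\subsection{Tensor Powers}\label{powers}

Let $N_0\subset D$ be a separable subfactor. Choose separable subfactors
$N_0\subset N_1\subset\cdots$ and flips $v_k\in N_{k+1}$ for $N_k$, and let
$N_\infty$ be the subalgebra they generate. Define homomorphisms
$T_k:GL_1(N_0)\to GL_1(N_k)$ by
\begin{equation}\label{T}
T_0(g)=g,\qquad T_{k+1}(g)=T_k(g)\cdot v_kT_k(g)v_k .
\end{equation}
Thus $T_k(g)$ is a copy of $g^{\otimes 2^k}$. The map $T_k$ preserves
unitaries, $\|T_k(g)\|\le\|g\|^{2^k}$, and $T_{k+1}(g)$ commutes with $v_k$.

\subsection{Operator Ideals}

Let $\M=D\vt B(\ell^2)$, with its semifinite trace $\tau$. Let $e_{kl}$
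($k,l\geq 0$) be the matrix units. We put $e=1\otimes e_{00}$ and identify $D$
with $e\M e$. Let $\F$ be the ideal of operators whose support has finite
trace. It is the directed union of the corners $q\M q\cong M_m(D)$ with
$\tau(q)=m$ an integer. For $p>0$ put
$$
\I_p=\{x\in\M:\ \tau(|x|^p)<\infty\}.
$$
Then $\F^2=\F$ and $\I_p^k=\I_{p/k}$. Von Neumann algebras are semihereditary,
so all ideals of $\M$ are flat as left and as right modules.

\section{On the Homology of the Unitary Group}\label{unit}

\subsection{Primitive Classes}\label{prim}

A class $z\in H_n(\Gamma)$, $n\geq 1$, is \emph{primitive} if the diagonal maps
it to $z\otimes 1+1\otimes z$. If $z$ is primitive and $\pi,\pi'$ are
homomorphisms from $\Gamma$ to a group with commuting images, then
\begin{equation}\label{add}
(\pi\pi')_*z=\pi_*z+\pi'_*z .
\end{equation}

Fix a primitive class $z$. Let $G$ stand either for $GL_1$ or for the unitary
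group $U$. Let $N\subset D$ be a separable subalgebra, and fix a copy of $R$ in
$D$ commuting with $N$. A sequence of homomorphisms $\pi_j:\Gamma\to G(N)$ is
\emph{bounded} if $\sup_j\|\pi_j(g)\|<\infty$ for every $g$. Given such a
sequence and orthogonal projections $p_j\in R$, we denote by
$\langle p_j,\pi_j\rangle\in H_n(G(D))$ the image of $z$ under the homomorphism
$$
g\longmapsto \sum_jp_j\pi_j(g)+1-\sum_jp_j .
$$

\begin{lemma}\label{double}
\begin{enumerate}
\item Suppose that $\pi_j=\pi_j'\pi_j''$, where $(\pi'_j)$ is bounded,
$\pi_j''=w_j\pi_j'w_j^*$ for unitaries $w_j\in N$, and the images of $\pi'_j$
and $\pi''_j$ commute. Then
$\langle p_j,\pi_j\rangle=2\langle p_j,\pi'_j\rangle$.
\item If $p_j'\in R$ are orthogonal projections with $\tau(p_j)=2\tau(p'_j)$,
then $\langle p_j,\pi_j\rangle=2\langle p'_j,\pi_j\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugate homomorphisms induce the same map on homology. For (1), use
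\eqref{add} and conjugation by $\sum p_jw_j+1-\sum p_j$. For (2), split each
$p_j$ into two projections of equal trace in $R$. Each of the two resulting
sequences is conjugate to $(p_j')$ by a unitary of $R$. Now use \eqref{add}.
\end{proof}

When tensor powers have been chosen as in \S\ref{powers}, we always take
$N=N_\infty$. We then denote by $f_0,f_1,\dots$ orthogonal projections in $R$
with $\tau(f_j)=2^{-j-1}$.

The next statement is the analogue, for our factors, of a theorem of de la
Harpe and McDuff on properly infinite algebras \cite{hm}.

\begin{lemma}\label{acyclic}
The group $U(D)$ is acyclic, and each of its countable subgroups lies in a
countable acyclic subgroup.
\end{lemma}

\begin{proof}
Suppose that $H_k(U(D))=0$ for $0<k<n$. Then every class in $H_n(U(D))$ is
primitive. Hence it is the image $\bar z$ of a primitive class
$z\in H_n(\Gamma)$ for some countable subgroup $\Gamma$. Choose
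$N_0\supset\Gamma$. By \eqref{add}, \eqref{T} and Lemma \ref{double},
$$
\langle f_j,T_j\rangle=\tfrac12\bar z+\langle f_{j+1},T_{j+1}\rangle
=\tfrac12\bar z+2\langle f_{j+1},T_j\rangle
=\tfrac12\bar z+\langle f_j,T_j\rangle ,
$$
where $j$ runs over all integers $\geq 0$. So $\bar z=0$.

The positive-degree homology of a countable subgroup therefore dies in a larger
countable subgroup. Iterating and taking the union gives the second assertion.
\end{proof}

\subsection{Gram Matrices}

Let $\U$ be the group of unitaries in $1+\F$. It is a directed union of groups
$U(M_m(D))$, so it is acyclic. It acts on $\M e\otimes e\M$ by
$g(x\otimes y)=gx\otimes yg^{-1}$.

\begin{proposition}\label{gram}
The group $H_n(\U;\M e\otimes e\M)$ is zero for $n>0$. For $n=0$ the map
$x\otimes y\mapsto yx$ identifies it with $D$.
\end{proposition}

\begin{proof}
Every element of a unital $C^*$-algebra is a $\Q$-linear combination of
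unitaries. If $u$ is a unitary in $q\M q$, then $2u=(u+1-q)-(-u+1-q)$. So $\U$
spans $\F^+$, and $H_0=e\F^+\otimes_{\F^+}\F^+e=D$.

Put $V=\M e$ and $W=V\oplus V$. The adjoint identifies the $\U$-modules $e\M$
and $V$, and $V\otimes V$ is a direct summand of $\bigwedge^2W$. It therefore
suffices to prove that $H_n(\U;\bigwedge^kW)=0$ for all $n>0$ and all $k$.

A $k$-simplex of the nerve of the additive group $W$ is a row
$X=(x_1,\dots,x_{2k})$ of elements of $V$. Its Gram matrix $X^*X$ belongs to
the cone $Q_k^+$ of positive elements of $M_{2k}(D)$, and every element of
$Q_k^+$ occurs. By polar decomposition, two rows with the same Gram matrix
differ by a partial isometry in $\F$. This partial isometry extends to an
element of $\U$. So $W^k/\U=Q_k^+$.

The stabilizer of $X$ is the unitary group in $1+(1-q)\F(1-q)$, where $q$ is
the range projection of $X$. It is again a directed union of groups
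$U(M_m(D))$, hence acyclic. Consequently
$$
H_*(W\rtimes\U)\cong H_*(Q_\bullet^+).
$$

The simplicial operators act on rows by integer matrices, $X\mapsto Xa$, and on
Gram matrices by $y\mapsto a^{t}ya$. So $Q^+_\bullet$ is a connected simplicial
commutative monoid with cancellation. Its degreewise group completion is the
simplicial vector space $Q_\bullet$ of self-adjoint matrices. The map
$Q_\bullet^+\to Q_\bullet$ induces an equivalence of classifying spaces in each
degree. Since both monoids are connected, it is a weak equivalence.

Now $Q_\bullet$ is a direct summand of $M_2(D)\otimes B\Q\otimes B\Q$, where
the nerve $B\Q$ has homotopy only in degree $1$. So $Q_\bullet$ is a $K(E,2)$
for a $\Q$-vector space $E$. Its homology is $\mathrm{Sym}^jE$ in degree $2j$
and zero in odd degrees.

Multiplication by $2$ on $W$ multiplies Gram matrices by $4$, so it acts on
$H_m(W\rtimes\U)$ as $2^m$. In the spectral sequence
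$$
E^2_{n,k}=H_n(\U;\textstyle\bigwedge^kW)\Longrightarrow H_{n+k}(W\rtimes\U)
$$
it acts on $E^2_{n,k}$ as $2^k$. Hence the spectral sequence degenerates, and
$E^2_{n,k}=0$ for $n>0$.
\end{proof}

\section{On the Hochschild and Periodic Cyclic Homology}\label{hoch}

Let $\pi:A\to B$ be a unital homomorphism, $X$ an $A$-bimodule, $Y$ a
$B$-bimodule, and $f:X\to Y$ an $A$-bimodule map. We write $(\pi,f)_*$ for the
induced map $HH_*(A;X)\to HH_*(B;Y)$.

We use the same notation when $\pi:\Gamma\to GL_1(B)$ is a group homomorphism,
$X$ is a $\Gamma$-module and $f(gx)=\pi(g)f(x)\pi(g)^{-1}$. In this case
$(\pi,f)_*$ is the composite
$H_*(\Gamma;X)\to H_*(\Gamma;Y)=HH_*(\Q\Gamma;Y)\to HH_*(B;Y)$.

\begin{lemma}\label{inter}
Let $\pi,\pi'$ be two homomorphisms and let $c\in B$ satisfy
$\pi(a)c=c\pi'(a)$ for all $a$. Let $f:X\to Y$ be a linear map with
$f(axa')=\pi'(a)f(x)\pi(a')$, or, in the group case,
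$f(gx)=\pi'(g)f(x)\pi(g)^{-1}$. Then $(\pi,cf)_*=(\pi',fc)_*$.
\end{lemma}

\begin{proof}
A chain homotopy is given by
$$
x\otimes a_1\otimes\dots\otimes a_n\mapsto\sum_{k=0}^n(-1)^k
f(x)\otimes\pi(a_1)\otimes\dots\otimes\pi(a_k)\otimes c\otimes
\pi'(a_{k+1})\otimes\dots\otimes\pi'(a_n).
$$
The group case follows by taking $A=\Q\Gamma$, with $Y$ as an $A$-bimodule via
$\pi'$ on the left and $\pi$ on the right.
\end{proof}

\subsection{Change of Coefficients}

\begin{proposition}\label{morita}
The maps $H_*(\U;\F)\to HH_*(\M;\F)\leftarrow HH_*(D)$ are isomorphisms. The
second is induced by $a\mapsto a\otimes 1$ on the algebra and by
$D=e\M e\subset\F$ on the coefficients.
\end{proposition}

\begin{proof}
For a vector space $Z$ consider the corresponding maps
$$
H_*(\U;\M e\otimes Z\otimes e\M)\to HH_*(\M;\M e\otimes Z\otimes e\M)
\leftarrow HH_*(D;D\otimes Z\otimes D).
$$
All three terms are $D\otimes Z$, concentrated in degree $0$, and the maps are
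isomorphisms. For the first term this is Proposition \ref{gram}; the other two
bimodules are projective.

The right $D$-module $\M e$ is a directed union of free modules, so it is flat.
Hence the bar complex $\M e\otimes D^{\otimes k}\otimes e\M$ resolves
$\M e\otimes_De\M=\F$. Its subcomplex $D\otimes D^{\otimes k}\otimes D$
resolves $D$. Apply the first paragraph to each term of these resolutions.
\end{proof}

The next proof rests on the fact that $1$ is a sum of commutators in $L^p$ for
$p<1$; compare \cite{dk}.

\begin{proposition}\label{lp}
For $0<p<1$ the map $HH_*(\M;\F)\to HH_*(\M;\I_p)$ is an isomorphism.
\end{proposition}

\begin{proof}
We must show that $HH_*(\M;\I_p/\F)=0$. Let $L^p(\M)$ be the space of possibly
unbounded $\tau$-measurable operators $y$ with $\tau(|y|^p)<\infty$. Let
$Y(\M)$ be its quotient by the operators whose support has finite trace.
Cutting off the spectrum of $|y|$ at $1$ shows that $\I_p/\F=Y(\M)$.

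Every class comes from $HH_*(\N;Y(\N))$, where $\N=N\vt B(\ell^2)$ and
$N\subset D$ is separable. Choose $R\subset D$ commuting with $N$, so that
$\N\vt R\subset\M$. Take orthogonal projections $p_j\in R$, $j\geq 1$, with
$\tau(p_j)=2^{-j}$. Split each $p_j$ into two halves and map each half onto
$p_{j+1}$. This gives partial isometries $a_1,a_2\in R$ with
$$
a_1^*a_1+a_2^*a_2=1,\qquad a_1p_ja_1^*=a_2p_ja_2^*=p_{j+1}.
$$
The operator $c=\sum_j(2^j-1)p_j$ lies in $L^p(R)$, because $p<1$, and
$$
\sum_{k=1}^2[a_k^*,a_kc]=c-\sum_{k=1}^2a_kca_k^*
=\sum_j(2^j-1)p_j-\sum_j(2^j-2)p_j=1 .
$$
The formula $\varphi_k(y)=y\otimes a_kc$ defines $\N$-bimodule maps
$Y(\N)\to Y(\M)$, and $y=\sum_k[a_k^*,\varphi_k(y)]$. Since $a_k^*$ commutes
with $\N$, Lemma \ref{inter} shows that $HH_*(\N;Y(\N))\to HH_*(\M;Y(\M))$ is
zero.
\end{proof}

\subsection{The Isomorphism $HH_*(D)\cong\C$}

\begin{theorem}\label{HH}
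The trace is an isomorphism $HH_0(D)\cong\C$, and $HH_n(D)=0$ for $n>0$.
\end{theorem}

\begin{proof}
By Propositions \ref{morita} and \ref{lp}, it suffices to show that
$H_n(\U;\F)\to HH_n(\M;\I_{1/2})$ is zero for $n>0$, and that for $n=0$ it
kills the elements of $D$ of trace zero.

A class in $H_n(\U;\F)$ comes from a corner $q\M q\cong M_m(D)$. Replacing $D$
by this corner does not change $\M$ or $\I_{1/2}$, so we may assume that $q=e$.
By Lemma \ref{acyclic}, the class then comes from $H_n(\Gamma;N_0)$, where
$N_0\subset D$ is a separable subfactor and $\Gamma\subset U(N_0)$ is acyclic.
Write $N_0=\C\oplus X$, where $X$ is the kernel of the trace. Since
$H_n(\Gamma;\C)=0$ for $n>0$, in all cases we have to show that
$$
(\pi_0,\iota)_*z=0\quad\text{in }HH_n(\M;\I_{1/2})
\qquad\text{for }z\in H_n(\Gamma;X),
$$
where $\pi_0(g)=g\otimes e_{00}+1-e$ and $\iota(x)=x\otimes e_{00}$.

In the notation of \S\ref{powers}, define $\mu_k:X\to N_k$ by
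$$
\mu_0(x)=x,\qquad \mu_{k+1}(x)=\tfrac12\bigl(\mu_k(x)+v_k\mu_k(x)v_k\bigr).
$$
By induction $\mu_k(gxg^{-1})=T_k(g)\mu_k(x)T_k(g)^{-1}$ and
$\|\mu_k(x)\|\le\|x\|$. The elements $\mu_k(x)$ and $v_k\mu_k(x)v_k$ have trace
zero and lie in commuting factors, so they are orthogonal in $L^2$. Thus
$\|\mu_k(x)\|_2=2^{-k/2}\|x\|_2$. As $\tau(|y|^{1/2})\le\|y\|_2^{1/2}$ for
$y\in D$, the maps
$$
\mu(x)=\sum_k\mu_k(x)\otimes e_{kk},\qquad
\mu'(x)=\sum_k\mu_{k+1}(x)\otimes e_{kk}
$$
take values in $\I_{1/2}$. Put also
$$
\pi(g)=\sum_kT_k(g)\otimes e_{kk},\quad
\pi'(g)=\sum_kT_{k+1}(g)\otimes e_{kk},\quad
v=\sum_kv_k\otimes e_{kk},\quad w=\sum_k1\otimes e_{k+1,k}.
$$

We have $\mu=\iota+w\mu'w^*$, $\pi(g)e=e\pi_0(g)$ and $\pi(g)w=w\pi'(g)$. Lemma
\ref{inter}, applied with $(c,f)=(e,\iota)$ and with $(c,f)=(w,\mu'w^*)$, gives
\begin{equation}\label{swindle}
(\pi,\mu)_*z=(\pi_0,\iota)_*z+(\pi',\mu')_*z .
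\end{equation}

Next, $\pi'(g)=\pi(g)\cdot v\pi(g)v$, and $v\pi(\Gamma)v$ commutes with
$\pi(\Gamma)$ and with $\mu(X)$. So $\mu$ is equivariant for $\pi'$ as well.
Since $\mu'=\frac12(\mu+v\mu v)$ and $v$ commutes with $\pi'(\Gamma)$, Lemma
\ref{inter} gives $(\pi',\mu')_*=(\pi',\mu)_*$.

Finally, let $\Gamma\times\Gamma$ act on $X$ through the first factor. Then
$\mu$ is equivariant for the homomorphism
$(g,g')\mapsto\pi(g)\cdot v\pi(g')v$. As $\Gamma$ is acyclic, the first
projection induces an isomorphism
$H_n(\Gamma\times\Gamma;X)\cong H_n(\Gamma;X)$. So the diagonal and the first
inclusion induce the same map, which means that $(\pi',\mu)_*=(\pi,\mu)_*$. Now
\eqref{swindle} gives $(\pi_0,\iota)_*z=0$.
\end{proof}

\subsection{The Trace Class Ideal}

A trace $\tau$ on an algebra $A$ defines a map
$\tau_*:HP_{2i}(A)\cong HP_0(A)\to HC_0(A)\to\C$. The filtration used below
goes back to Goodwillie \cite{g1} and Wodzicki \cite{wod}.

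\begin{corollary}\label{HP}
We have $HN_n(D)=0$ for $n\geq 1$. Moreover $HP_{2i-1}(\I_1)=0$, and
$\tau_*:HP_{2i}(\I_1)\to\C$ is an isomorphism.
\end{corollary}

\begin{proof}
Theorem \ref{HH} gives the first assertion, and gives the others with $D$ in
place of $\I_1$. So we must show that $D\to\I_1$ is an isomorphism on $HP$. We
use that $HP$ satisfies excision \cite{cq} and vanishes on nilpotent algebras
\cite{g1}, and that a map which is an isomorphism on $HC$ is one on $HP$.

The map $D\to\F$ is an isomorphism on $HC$, by Morita invariance and passage to
the direct limit. The quotient $\I_1/\I_{1/2}$ is nilpotent. By excision it
remains to prove that $\M/\F\to\M/\I_{1/2}$ is an isomorphism on $HC$.

For an ideal $Y$, the algebra $\M/Y$ is quasi-isomorphic to the differential
graded algebra $\M\oplus Y[1]$, whose differential is the inclusion. Filter
Connes' cyclic complex of this algebra by the number $k$ of letters from
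$Y[1]$. The filtration is finite in each degree, and the piece $k=0$ does not
depend on $Y$. For $k\geq 1$ the graded piece consists of cyclic words. Up to a
shift, it is the complex of $\Z/k$-coinvariants of
$$
\bigoplus_{n_1,\dots,n_k}Y\otimes\M^{\otimes n_1}\otimes\dots\otimes
Y\otimes\M^{\otimes n_k},
$$
with the bar differentials. Since $Y$ is flat, the displayed complex computes
$HH_*(\M;Y^k)$. By Proposition \ref{lp}, the map
$HH_*(\M;\F)\to HH_*(\M;\I_{1/(2k)})$ is an isomorphism for every $k\geq1$. So
we have a quasi-isomorphism on all graded pieces.
\end{proof}

\section{On the Infinitesimal $K$-theory of the Trace Class Ideal}\label{inf}

Let $\Kinf(A)$ be the homotopy fibre of the Goodwillie--Jones character
$K(A)\to HN(A)$. An algebra $A$ is \emph{$\Kinf$-regular} if
$\Kinf_*(A)\to\Kinf_*(A[t_1,\dots,t_m])$ is an isomorphism for all $m$. Let
$KH$ be homotopy $K$-theory and $\Ll\subset B(\ell^2)$ the ideal of trace class
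operators. We use the following known results.

\begin{enumerate}
\item[(I)] $\Kinf$ takes every extension of algebras to a long exact sequence
\cite{cor}, and it vanishes on nilpotent algebras \cite{g2}.
\item[(II)] For $\Kinf$-regular $A$ there is a natural exact sequence
\cite[\S 2.2]{ct}
$$
KH_{n+1}(A)\xrightarrow{ch}HP_{n+1}(A)\to\Kinf_n(A)\to KH_n(A)
\xrightarrow{ch}HP_n(A).
$$
\item[(III)] For a Banach algebra $L$, the projective tensor product
$L\hat\otimes\Ll$ is $\Kinf$-regular, and
$KH_*(L\hat\otimes\Ll)\to\Ktop_*(L\hat\otimes\Ll)$ is an isomorphism
\cite[Theorem 6.2.1]{ct}.
\item[(IV)] For Banach algebras, $ch$ is compatible with Karoubi's Chern
character from $\Ktop$ to continuous periodic cyclic homology \cite[\S 4]{ct}.
For $i\geq1$ the latter sends the Bott generator of $\Ktop_{2i}(\C)$ to a
nonzero complex number $\kappa_i$; see \cite{kar}.
\end{enumerate}

\begin{proposition}\label{kinf}
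For $i\geq 1$ we have $\Kinf_{2i}(\I_1)=0$ and
$\Kinf_{2i-1}(\I_1)\cong\C/\kappa_i\R$. The isomorphism is induced by
$\tau_*:HP_{2i}(\I_1)\to\C$.
\end{proposition}

\begin{proof}
The ideal $\I_1$ is a Banach algebra for the norm $\|x\|+\tau(|x|)$. A unitary
$\ell^2\otimes\ell^2\cong\ell^2$ gives a bounded homomorphism
$\I_1\hat\otimes\Ll\to\I_1$. Its composite with $x\mapsto x\otimes e_{00}$ has
the form $x\mapsto wxw^*$ for an isometry $w\in\M$. Such a map induces the
identity on every $M_2$-stable functor \cite[Proposition 2.2.6]{cor2}. This
applies to $KH$, to $\Ktop$ and to $\Kinf(-[t_1,\dots,t_m])$, which are
$M_2$-stable by excision and Morita invariance. So by (III) the algebra $\I_1$
is $\Kinf$-regular, and $KH_*(\I_1)=\Ktop_*(\I_1)$.

The algebra $\I_1$ is a dense ideal in the $C^*$-inductive limit of the finite
corners $q\M q$. Hence its odd topological $K$-groups vanish, and the trace
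identifies the even ones with $\R$. Apply (IV) to the homomorphisms
$\C\to\I_1$, $1\mapsto q$. We see that $\tau_*\circ ch:\R\to\C$ is
multiplication by $\kappa_i$ in degree $2i$. The result follows from (II) and
Corollary \ref{HP}.
\end{proof}

By Corollary \ref{HP}, the map $\Kinf_n(D)\to K_n(D)$ is an isomorphism for
$n\geq 1$. So we can make the following definition.

\begin{definition}
For $n\geq 1$, let $r_n$ be the composite
$K_n(D)\cong\Kinf_n(D)\to\Kinf_n(\I_1)$.
\end{definition}

\section{Approximate Excision}\label{exc}

We shall have to represent $K$-classes of an ideal by matrices close to $1$.
The ideals in question do not satisfy excision, so this requires an argument.
It follows \cite[\S 1]{sw} and its version for pro-rings in \cite{gh}; the use
of central elements is as in \cite{ns}.

Let $P$ be a unital algebra and $\lambda\in P$ a central non-zero-divisor.
Assume that $1+t\lambda^s$ is invertible for all rational $t\geq 0$ and all
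integers $s\geq 1$. Put
$$
J_s=\lambda^sP,\qquad L=GL(\Q),\qquad G_s=GL(J_s)=\ker\bigl(GL(J_s^+)\to L\bigr).
$$
Let $\Phi_s:G_s\times L\to GL(J_s^+)$ be the block sum which places the first
matrix in the odd coordinates and the second in the even ones.

\begin{proposition}\label{pro}
For every $n$, the maps $\Phi_s$ induce an isomorphism of pro-vector spaces
$\{H_n(G_s\times L)\}_s\to\{H_n(GL(J_s^+))\}_s$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Fix $m$ and $k\geq 1$. The element $1+t\lambda^s$ is central in
$GL_m(J_s)$, so it acts as the identity on
$H_*(GL_m(J_s);\bigwedge^kJ_s^m)$. Its action on $\bigwedge^kJ_s^m$ is a
polynomial in $t$ with equivariant coefficients. The coefficient of $t^k$ is
$\bigwedge^k(\lambda^s)$, which therefore acts as zero on homology. The
inclusion $J_{2s}^m\subset J_s^m$ is the composite of an equivariant
isomorphism $J_{2s}^m\cong J_s^m$ with multiplication by $\lambda^s$. Hence the
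map
$$
H_*(GL_m(J_{2s});\textstyle\bigwedge^kJ_{2s}^m)\to
H_*(GL_m(J_s);\textstyle\bigwedge^kJ_s^m)
$$
is zero.

Let $Z_s$ be the kernel of $H_n(J_s^m\rtimes GL_m(J_s))\to H_n(GL_m(J_s))$. By
the Hochschild--Serre spectral sequence it has a natural filtration of length
$n$, whose quotients are subquotients of the groups just considered. So
$Z_{2^ns}\to Z_s$ is zero. The same holds with rows in place of columns.

\emph{Step 2.} Let $W_{n,s}$ be the image of $H_n(G_{2^ns})$ in $H_n(G_s)$. We
claim that $L$ acts trivially on it. Let $x\in H_n(GL_m(J_{2^ns}))$. Conjugation
by $g=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$, with
$u\in\Q^m$, takes $y\in GL_m(J_{2^ns})$ to
$\left(\begin{smallmatrix}y&u-yu\\0&1\end{smallmatrix}\right)$. Thus
$g_*x-x$ comes from $Z_{2^ns}$, and it vanishes in $H_n(G_s)$. The same is true
for the transpose of $g$.

These matrices generate $SL_{m+1}(\Q)$, and $m$ may be increased at will. Any
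$g\in L$ acts on $GL_m(J_s)$ as a matrix $g\oplus(\det g)^{-1}$ of large size
does. This proves the claim.

\emph{Step 3.} The map $\Phi_s$ is a map between two extensions of $L$ by
$G_s$. On each $GL_m$, both the odd and the even embedding are conjugations by
permutation matrices. So they induce the identity on $W_{n,s}$ and on $H_*(L)$
respectively. The inclusion $\{W_{n,s}\}_s\to\{H_n(G_s)\}_s$ is an isomorphism
of pro-$L$-modules. Therefore $\Phi_s$ induces a pro-isomorphism on the
$E^2$-terms of the two Hochschild--Serre spectral sequences, and hence on their
abutments.
\end{proof}

\section{Summation of Small Classes}\label{sum}

In this section we prove that $r_n$ is injective. Fix $n\geq 1$ and
$\zeta\in K_n(D)$ with $r_n(\zeta)=0$.

Let $P$ be the algebra of bounded sequences $x=(x_j)_{j\geq 0}$ with
$x_j\in D\otimes M_2^{\otimes j}$. Let $\lambda=(2^{-j})_j$, so that $J_s$
consists of the sequences with $\|x_j\|=O(2^{-sj})$. We index the matrix units
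of $M_2$ by $0$ and $1$. Define homomorphisms $S:P\to P$ and
$\varepsilon,\Delta:D\to P$ by
$$
(Sx)_0=0,\quad (Sx)_{j+1}=x_j\otimes e_{00},\qquad
\varepsilon(a)=(a,0,0,\dots),\qquad
\Delta(a)=(a\otimes e_{00}^{\otimes j})_j .
$$
Each $J_s$ is preserved by $S$ and contains $\varepsilon(D)$, and
$\Delta=\varepsilon+S\Delta$.

\subsection{A Telescoping Identity}

\begin{lemma}\label{tele}
For every $s\geq 1$ there is $y\in K_n(J_s)$ with
$\varepsilon_*\zeta=y-S_*y$.
\end{lemma}

\begin{proof}
Regard $\zeta$ as an element of $\Kinf_n(D)$. It is enough to find $y$ in
$\Kinf_n(J_s)$. Let $E=\{x\in P: x-Sx\in J_s\}$. This is a subalgebra
containing $\Delta(D)$ and $J_s$. We first show that $\Delta_*\zeta$ vanishes
in $\Kinf_n(E/J_s)$.

Put $p=1/s$. Since $\I_1/\I_p$ is nilpotent, (I) shows that $\zeta$ vanishes in
$\Kinf_n(\I_p)$. The functor $\Kinf$ commutes with countably directed unions,
because $K$ and $HN$ do. So $\zeta$ comes from a class over a countable
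subalgebra $D_0\subset D$, and this class vanishes over a countable
self-adjoint subalgebra $A=\{x_1,x_2,\dots\}$ of $\I_p$ containing $D_0$.

Choose $C_k>0$ with $\sum_kC_k^{-p}\tau(|x_k|^p)\le\frac12$. For $j\geq 1$ let
$q_j'$ be the supremum over $k$ of the spectral projections of $|x_k|$ for the
intervals $(C_k2^{-sj},\infty)$. Chebyshev's inequality gives
$\tau(q_j')\le 2^{j-1}$. So we can choose projections
$e=q_0\le q_1\le\cdots$ with $q_j\geq q_j'$ and $\tau(q_j)=2^j$. Since $A$ is
self-adjoint,
$$
\|x(1-q_j)\|+\|(1-q_j)x\|=O(2^{-sj})\qquad\text{for every }x\in A .
$$
Identify $q_j\M q_j$ with $D\otimes M_2^{\otimes j}$, so that the inclusions
become $x\mapsto x\otimes e_{00}$. By the estimate, $x\mapsto(q_jxq_j)_j$ is a
homomorphism $A\to E/J_s$, and it agrees with $\Delta$ on $D_0$. So
$\Delta_*\zeta$ vanishes in $\Kinf_n(E/J_s)$. By excision it is the image of
some $y\in\Kinf_n(J_s)$.

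Consider the algebra $\{(x,x')\in E\times P: x-x'\in J_s\}$. It is an extension
of $E$ by $0\times J_s$, with the two sections $x\mapsto(x,x)$ and
$x\mapsto(x,Sx)$. By excision, the difference of the induced maps is a
homomorphism $d:\Kinf_n(E)\to\Kinf_n(J_s)$. The functor $\Kinf$ is additive on
sums of orthogonal homomorphisms. On $J_s$ and on $\Delta(D)$ we have the
orthogonal decompositions
$$
(x,x)=(x,0)+(0,x),\quad (x,Sx)=(x,0)+(0,Sx),\quad
(\Delta a,\Delta a)=(\Delta a,S\Delta a)+(0,\varepsilon a).
$$
So $d$ takes the image of $y$ to $y-S_*y$, and it takes $\Delta_*\zeta$ to
$\varepsilon_*\zeta$.
\end{proof}

Let $h:K_n(A)\to H_n(GL(A))$ be the Hurewicz map of a unital algebra $A$. Its
image consists of primitive classes. By the Milnor--Moore theorem its kernel is
the torsion subgroup.

\begin{lemma}\label{telehom}
There is a primitive class $z\in H_n(GL(J_2))$ with
$\varepsilon_*h(\zeta)=z-S_*z$.
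\end{lemma}

\begin{proof}
By Proposition \ref{pro}, choose $s_1\geq 2$ so that the transition from $s_1$
to $2$ kills the kernel of $\Phi_{s_1*}$ in degrees $\le n$. Then choose
$s\geq s_1$ so that the image of $H_n(GL(J_s^+))$ in $H_n(GL(J_{s_1}^+))$ lies
in the image of $\Phi_{s_1*}$.

Take $y\in K_n(J_s)\subset K_n(J_s^+)$ as in Lemma \ref{tele}. At level $s_1$
write $h(y)=\Phi_{s_1*}z_1$. The map $\Phi_{s_1*}$ commutes with $S_*$ and with
the coproduct. It takes $\varepsilon_*h(\zeta)\otimes 1$ to
$h(\varepsilon_*\zeta)$. Therefore
$z_1-S_*z_1-\varepsilon_*h(\zeta)\otimes 1$ lies in the kernel of
$\Phi_{s_1*}$, and the reduced coproduct of $z_1$ lies in the kernel of
$\Phi_{s_1*}\otimes\Phi_{s_1*}$. Both vanish at level $2$. Let $z$ be the image
of $z_1$ under $G_{s_1}\times L\to G_2\times L\to G_2$.
\end{proof}

\subsection{The Injectivity of $r_n$}

\begin{theorem}\label{inj}
The map $r_n$ is injective for every $n\geq 1$.
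\end{theorem}

\begin{proof}
The group $K_n(D)$ is torsion free. Indeed, a class of order dividing $m$ comes
from a class of order dividing $m$ over a separable subalgebra $N$. By Lemma
\ref{examples}(3) the inclusion $N\to D$ factors through the unital map
$N\to M_m(N)$, which induces multiplication by $m$. So it suffices to show that
$h(\zeta)=0$.

For large $m$, the class $h(\zeta)$ comes from a primitive class
$z_0\in H_n(GL_m(D))$, the class $z$ of Lemma \ref{telehom} comes from a
primitive class of $GL_m(J_2)$, and $\varepsilon_*z_0=z-S_*z$ holds in
$H_n(GL_m(J_2))$. Replacing $D$ by $M_m(D)$, we may assume that $m=1$. An
element of $GL_1(J_2)$ is a sequence $g=(g_j)$ of invertible elements with
$\|g_j-1\|=O(4^{-j})$, and
$$
(Sg)_0=1,\qquad (Sg)_{j+1}=g_j\otimes e_{00}+1\otimes e_{11},\qquad
\varepsilon(g_0)=(g_0,1,1,\dots).
$$
Choose countable subgroups $\Gamma_0\subset GL_1(D)$ and
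$\Gamma\subset GL_1(J_2)$, with $\varepsilon\Gamma_0\subset\Gamma$ and
$S\Gamma\subset\Gamma$, over which $z_0$ and $z$ are defined, are primitive,
and satisfy the identity above.

Let $N\subset D$ be a separable subalgebra containing $\Gamma_0$ and all matrix
entries of all $g_j$, for $g\in\Gamma$. Choose a copy of the infinite tensor
product of algebras $M_2$ in $D$ commuting with $N$. We obtain compatible
unital inclusions of the algebras $N\otimes M_2^{\otimes j}$ in a separable
subfactor $N_0\subset D$. Define $\rho_j,\rho'_j,\rho''_j:\Gamma\to GL_1(N_0)$
by
$$
\rho_j(g)=g_j,\qquad \rho'_j(g)=g_j\otimes e_{00}+1\otimes e_{11},\qquad
\rho''_j(g)=1\otimes e_{00}+g_j\otimes e_{11}.
$$
Then $\rho_j=\rho_j'\rho_j''$. The two factors have commuting images, and they
are conjugate by the unitary $1\otimes(e_{01}+e_{10})\in N_0$. Moreover
$\rho_{j+1}\circ S=\rho_j'$.

Choose tensor powers $T_k$ for $N_0$ and projections $f_j$ as in \S\ref{prim}.
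The sequences $(T_{2j+k}\rho_j)_j$ and $(T_{2j+k}\rho'_j)_j$ are bounded for
$0\le k\le 2$, because $(1+C4^{-j})^{4^{j+1}}\le\exp(4C)$. So we can define a
homomorphism
$$
\Sigma:\Gamma\to GL_1(D),\qquad \Sigma(g)=\sum_{j\geq 0}f_j\,T_{2j}(\rho_j(g)).
$$
In the notation of \S\ref{prim},
\begin{align*}
\Sigma_*S_*z&=\langle f_{j+1},T_{2j+2}\rho_j'\rangle
=4\langle f_{j+1},T_{2j}\rho'_j\rangle\\
&=2\langle f_{j+1},T_{2j}\rho_j\rangle
=\langle f_j,T_{2j}\rho_j\rangle=\Sigma_*z .
\end{align*}
The second equality is Lemma \ref{double}(1), applied twice to \eqref{T}. The
third is Lemma \ref{double}(1), applied to
$T_{2j}\rho_j=T_{2j}\rho_j'\cdot T_{2j}\rho_j''$. The fourth is Lemma
\ref{double}(2).

Hence $\Sigma_*\varepsilon_*z_0=0$. On the other hand
$\Sigma\varepsilon(g_0)=f_0g_0+1-f_0$ with $\tau(f_0)=\frac12$. By Lemma
\ref{double}(2), the image of $z_0$ in $H_n(GL_1(D))$ is
$2\Sigma_*\varepsilon_*z_0$. So $h(\zeta)=0$.
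\end{proof}

\section{The Isomorphism $K_{2i-1}(D)\cong\R$}\label{iso}

\subsection{The Borel Regulator}

Let $A$ be a unital $C^*$-algebra with a tracial state $\tau$, and let
$n=2i-1$. Consider the convex cone of positive invertible elements
$x\in M_m(A)$. On it the form
$$
\theta_n=(\sqrt{-1})^{\,i-1}\,(\Tr\otimes\tau)\bigl((x^{-1}dx)^n\bigr)
$$
is real, closed, and invariant under $x\mapsto gxg^*$. For
$g_0,\dots,g_n\in GL_m(A)$, integrate $\theta_n$ over the affine simplex with
vertices $g_kg_k^*$. By Stokes' theorem this is a group cocycle, and it is
compatible with increasing $m$. Evaluating it on Hurewicz images gives a
homomorphism
$$
b_n:K_n(A)\to\R ,
$$
which is natural for trace-preserving unital $*$-homomorphisms.

For $n=1$ this is twice the logarithm of the Fuglede--Kadison determinant. For
$A=\C$ it is a nonzero multiple of Borel's regulator \cite{bur,ham}. By Borel's
theorem \cite{bor}, it is nonzero on the image of $K_n(\Q(\sqrt{-1}))$ for
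every odd $n$.

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $D$ be a $\mathrm{II}_1$ factor with flips, for example $D=R^\omega$. Then
for every $i\geq 1$ we have $K_{2i}(D)=0$, and
$b_{2i-1}:K_{2i-1}(D)\to\R$ is an isomorphism.
\end{theorem}

\begin{proof}
The even case follows from Theorem \ref{inj} and Proposition \ref{kinf}. Let
$n=2i-1$. The same two results show that $r_n:K_n(D)\to\C/\kappa_i\R$ is
injective.

Put $F=\Q(\sqrt{-1})$ and choose $\xi\in K_n(F)$ with $b_n(\xi)\neq 0$. Since
$HN_n(F)=0$, the class $\xi$ lifts to $\Kinf_n(F)$. Embed $F$ in $\Ll$ as
$Fe_{00}$. By (III) we have $KH_n(\Ll)=0$. So by (II) the image of the lift in
$\Kinf_n(\Ll)$ comes from some $\eta\in HP_{2i}(\Ll)$. Put $c=\Tr_*\eta\in\C$.

For $0<t\le 1$ choose a projection $p_t\in D$ of trace $t$. The homomorphism
$\Ll\to\I_1$, $x\mapsto p_t\otimes x$, multiplies traces by $t$, and it maps
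$F$ into $D$. Let $\xi_t\in K_n(D)$ be the image of $\xi$. By the naturality of
(II), and by the formula for $\theta_n$,
$$
r_n(\xi_t)=tc\bmod\kappa_i\R,\qquad b_n(\xi_t)=t\,b_n(\xi).
$$
In particular $\xi_1\neq 0$, so $c\notin\kappa_i\R$ by the injectivity of
$r_n$. Every element of $\C/\kappa_i\R$ is therefore the class of $tc$ for a
unique $t\in\R$. It follows that $r_n$ is bijective, that the $\xi_t$ generate
$K_n(D)$, and that $b_nr_n^{-1}$ is the isomorphism $tc\mapsto t\,b_n(\xi)$.
\end{proof}

\begin{corollary}\label{kill}
Let $M$ be any $\mathrm{II}_1$ factor, and let $\zeta\in K_n(M)$ with
$n\geq 1$. Then $\zeta$ vanishes in some $\mathrm{II}_1$ factor containing $M$
as a subfactor if and only if $n$ is even or $b_n(\zeta)=0$. If $M=R$, the
larger factor can be taken isomorphic to $R$.
\end{corollary}

\begin{proof}
The condition is necessary by the naturality of $b_n$. For the converse, apply
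Theorem \ref{main} to the factor $D$ of Lemma \ref{examples}(2), and use that
$K_n$ commutes with directed unions.
\end{proof}

\subsection{Ultrapowers of Simple $C^*$-algebras}

We pass to $C^*$-algebras through the trace-kernel extension, in the manner of
\cite{kr,sch}. Here $\JS$ denotes the Jiang--Su algebra.

\begin{theorem}\label{cstar}
Let $B$ be a unital simple separable nuclear $\JS$-stable $C^*$-algebra with a
unique tracial state $\tau$. Let $A=B_\omega$ be its norm ultrapower, with the
limit trace $\tau$. Then the isomorphisms \eqref{intro2} hold for all
$i\geq 1$.
\end{theorem}

\begin{proof}
The weak closure of $B$ in the representation defined by $\tau$ is $R$
\cite{con}. By Kaplansky's density theorem there is an extension
$$
0\to J\to A\to R^\omega\to 0,\qquad J=\{a\in A:\tau(a^*a)=0\}.
$$

We claim that $K_*(J)\to\Ktop_*(J)$ is an isomorphism. Let $a\in J$ be a
positive contraction, represented by positive contractions $a_k\in B$, and let
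$\delta>0$. Put $c_k=(1-a_k/\delta)_+$ and
$d_\tau(x)=\lim_m\tau(x^{1/m})$. For $\omega$-almost all $k$ we have
$\tau(a_k)<\delta/2$, and then
$$
d_\tau\bigl((a_k-\delta)_+\bigr)<\tfrac12<d_\tau(c_k).
$$
By strict comparison \cite{ror}, $(a_k-\delta)_+$ is Cuntz subequivalent to
$c_k$. So there are $x_k\in B$ with $x_k^*x_k=(a_k-2\delta)_+$ and
$x_kx_k^*\in\overline{c_kBc_k}$. They define $x\in J$ with
$\|x^*x-a\|\le 2\delta$ and $(x^*x)(xx^*)=0$.

Every separable $C^*$-subalgebra of $J$ lies in a separable one in which such
$x$ exist for all $a$ and $\delta$. The latter is stable by \cite[Theorem 2.1
and Proposition 2.2]{hr}. So $J$ is a directed union of stable $C^*$-algebras,
and the claim follows from \cite[Theorem 10.9]{sw}.

By excision \cite{sw}, the extension gives long exact sequences in both
theories, compatible with the comparison map. For $n\geq 1$ the map
$K_n(R^\omega)\to\Ktop_n(R^\omega)$ is zero: its target vanishes for odd $n$,
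and by Theorem \ref{main} its source vanishes for even $n$. Together with the
claim, this shows that the algebraic boundary maps
$K_n(R^\omega)\to K_{n-1}(J)$ vanish for $n\geq 1$. We obtain exact sequences
\begin{gather*}
0\to\Ktop_n(J)\to K_n(A)\to K_n(R^\omega)\to 0\qquad(n\geq 1),\\
0\to K_0(J)\to K_0(A)\xrightarrow{\tau}\R\to\Ktop_1(J)\to\Ktop_1(A)\to 0 .
\end{gather*}
For even $n$ they give $K_n(A)\cong\ker\tau$. For odd $n$ they show that
$K_n(A)\to\Ktop_1(A)$ is onto, and that its kernel is an extension of $\R$ by
$\R/\tau(K_0(A))$. Both extensions split, because their kernels are divisible.
\end{proof}

\begin{remark}
For $B=\JS$ the trace identifies $K_0(\JS_\omega)$ with $\Z$. Also
$\Ktop_1(\JS_\omega)=0$, since $\JS$ has stable rank one and a connected
unitary group of finite exponential length \cite{lin}. Thus
$K_{2i}(\JS_\omega)=0$ and $K_{2i-1}(\JS_\omega)\cong\C^\times$ for all
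$i\geq 1$.
\end{remark}

\end{document}
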